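# The Euclidean dimension bound for holomorphic functions under nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $M$ be a complete connected noncompact Kähler manifold of complex dimension $n$, and let $r$ be the distance from a point. For a holomorphic function $f\ne0$ put
$$\deg f=\limsup_{R\to\infty}\frac{\log\sup_{r\le R}|f|}{\log R}.$$
Let $\mathcal O_t$ consist of $0$ and the functions of degree at most $t$. It contains every $f$ with $|f|\le C(1+r)^t$. Write $h(t)=\dim_{\mathbb C}\mathcal O_t$. On $\mathbb C^n$, for integers $d\geq 0$,
$$h(d)=P_n(d):=\binom{n+d}{n}.$$

**Known results.** Yau conjectured that $h(d)\le P_n(d)$ under nonnegative bisectional curvature. This was proved by Ni [Ni] and Chen–Fu–Yin–Zhu [CFYZ]. Liu [L1] extended it to nonnegative holomorphic sectional curvature.

Under $\mathrm{Ric}\ge0$ the problem is the holomorphic counterpart of Yau's question on harmonic functions. To my knowledge, the Euclidean bound was known only for $n=1$ and for linear growth [LT]. Liu [L2] proved a bound $Cd^n$ under Euclidean volume growth. The best general result is Wang's bound $C(n)(1+d)^n$ [W], which has the right exponent but an unspecified constant. For harmonic functions the Euclidean bound is false, and in real dimension three it fails in every sufficiently large integer degree [O].

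**New results.** From now on the only curvature assumption is $\mathrm{Ric}\ge0$. Nothing is assumed about volume growth or tangent cones.

**Theorem A.** *There is $d_0(n)$, depending only on $n$, such that*
$$h(d)\le\binom{n+d}{n}\qquad\text{for every integer }d\ge d_0(n).$$
*Equality for one such $d$ holds if and only if $M$ is holomorphically isometric to $\mathbb C^n$. One can take $d_0(1)=d_0(2)=1$. The inequality also holds for $d=1,2$ in every dimension.*

**Theorem B.** *For every integer $d\ge1$,*
$$\sum_{j=0}^d h(j)\le\sum_{j=0}^dP_n(j),$$
*with equality only for $\mathbb C^n$. Moreover, $h(d)\le\min\{e,\,1+\frac d{n+1}\}\,P_n(d)$.*

The left-hand sum is $\dim\mathcal O_d(M\times\mathbb C)$. So the exact bound holds in all degrees for manifolds with a Euclidean factor $\mathbb C$.

**Theorem C.** *Let $v\in[0,1]$ be the asymptotic volume ratio of $M$. Then $\lim_{t\to\infty}n!\,h(t)/t^n$ exists and is at most $v$.*

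Equality holds for the product of $\mathbb C^{n-1}$ with a smoothed cone of angle $2\pi v$.

**Corollary D.** *A compact connected Sasakian manifold of dimension $2n-1\ge3$ with $\mathrm{Ric}\ge2n-2$ has at most $2n^2+3n$ Laplace eigenvalues in $[0,4n]$, counted with multiplicity. Equality holds exactly for the round sphere.*

The problem is thus settled for surfaces, and for all but finitely many degrees in each dimension. I do not prove the exact bound for $n\ge3$ and $3\le d<d_0(n)$, where Theorem B is the best I obtain. The constant $d_0(n)$ comes from compactness and is not explicit.

**Method.** Chu, Wang and Zhang [CWZ] bound the multiplicity of the first eigenvalue of a Kähler manifold using only Ricci curvature. Bochner's formula turns eigenfunctions into Killing fields, and these are counted by their jets at one point. We also combine Bochner's formula and jet counting, with jets of all orders. In Corollary D their argument appears in its original form.

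A function in $\mathcal O_d$ need not be determined by its $d$-jet. For example, on Stenzel's Ricci-flat affine quadric, the equation of a tangent hyperplane has degree $n/(n-1)$ and vanishes to order $2$. We therefore apply Bochner's formula to the *determinant* of the jet map. This shows that vanishing order is at most degree on average.

For compact Fano manifolds, Lyu and Zhang [LZ] proved an averaged inequality of this kind from slope semistability; see their paper for its antecedents in work of Ran and Fujita. The noncompact case needs two further ingredients. One is a scale-invariant estimate for a tensor involving derivatives of arbitrarily high order (§2). The other is a lattice point theorem (§5), because here the averaged inequality does not directly give the exact bound.

## 2. A Wronskian estimate

Let $V$ be a space of holomorphic functions of finite dimension $N\ge1$. Let $V_j(x)$ be the subspace vanishing to order at least $j$ at $x$. On the complement $M^\circ$ of a proper analytic subset, all $V_j(x)$ have their generic dimensions and form holomorphic subbundles of $M^\circ\times V$. Put
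$$r_j=\operatorname{rank}V_j/V_{j+1},\qquad J(V)=\sum_j jr_j .$$

**Proposition 1.** *Every basis $f_1,\dots,f_N$ of $V$ satisfies $J(V)\le\sum_a\deg f_a$.*

*Proof.* Assume $J=J(V)\ge1$, and let $s$ be the last index with $r_s>0$. Fix a Hermitian inner product on $V$, and write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$.

We use Bochner's formula in the following form. Since $\mathrm{Ric}\ge0$, a holomorphic section $Z$ of a direct sum of bundles $(T^{*1,0}M)^{\otimes k}$, $k\ge0$, satisfies
$$\Delta\log|Z|^2\ge0\quad\text{where }Z\neq0.\tag{1}$$

*Step 1: the jet maps.* Taking $j$-th derivatives defines $\Phi_j:V_j\to(T^{*1,0})^{\otimes j}$, with kernel $V_{j+1}$. Let $x\mapsto f_x$ be a local holomorphic section of $V_{j+1}$, and let $\dot f\in V$ be its derivative in a direction $\zeta$. Differentiating the identities $(\partial^\gamma f_x)(x)=0$ for $|\gamma|\le j$ gives
$$\dot f\in V_j(x),\qquad \Phi_j(\dot f)=-\iota_\zeta\Phi_{j+1}(f_x).\tag{2}$$
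Let $b_j$ be the Hilbert–Schmidt norm of the second fundamental form of $V_{j+1}\subset M^\circ\times V$. Since $\Phi_j$ kills $V_{j+1}$, (2) gives the operator norm bound
$$\|\Phi_{j+1}\|\le b_j\|\Phi_j\|.\tag{3}$$

*Step 2: partial Wronskians.* Put $N_j=r_0+\dots+r_j$. Let $k_1\le\dots\le k_{N_j}$ list each $i\le j$ exactly $r_i$ times. In local coordinates let $D^k\in V^*\otimes(T^{*1,0})^{\otimes k}$ be the array of $k$-th partial derivatives. Set
$$W_j=D^{k_1}\wedge\dots\wedge D^{k_{N_j}},$$
taking the wedge product in $V^*$ and the tensor product in the cotangent factors.

A coordinate change alters $D^k$ by derivatives of order less than $k$. These span a subspace of $V^*$ of dimension at most $N_{k-1}$. Each resulting error term has $N_{k-1}+1$ factors in such a subspace, so it vanishes. Hence $W_j$ is a holomorphic tensor on all of $M$.

On $M^\circ$ let $a_i$ be the product of the nonzero singular values of $\Phi_i$, and put $w_j=a_0\cdots a_j$. In an orthonormal basis adapted to the filtration, $W_j$ is a block triangular determinant. So $w_j$ is a positive constant multiple of $|W_j|$.

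Locally on $M^\circ$ we can write $W_j=\sigma\otimes Z$. Here $\sigma$ is a holomorphic frame of $\det(V/V_{j+1})^*\subset\Lambda^{N_j}V^*$, and $Z$ is a holomorphic covariant tensor. The curvature formula for subbundles of a flat bundle gives $\Delta\log|\sigma|^2=b_j^2$. By (1), $\Delta\log w_j^2\ge b_j^2$. Thus $y_j=w_j^{2/J}$ satisfies
$$J\,\Delta y_j\ge y_jb_j^2\quad\text{on }M^\circ.\tag{4}$$
The function $y_j$ is continuous and subharmonic on all of $M$. Indeed, up to a constant it is the locally uniform limit of $(|W_j|^2+\delta)^{1/J}$, which is smooth and subharmonic by (1).

*Step 3: iteration.* Suppose $\|\Phi_0\|\le1$ on $B(x,4^s)$. At a point of $M^\circ$ in this ball, choose $i<j$ with $b_i$ maximal. By (3), $a_l\le b_i^{\,lr_l}$ for $l\le j$. So either $w_j\le1$ or $w_j\le w_ib_i^J$. By (4),
$$y_j\le1+J\sum_{i<j}\Delta y_i\quad\text{on }B(x,4^s)\cap M^\circ.\tag{5}$$

We use two standard consequences of $\mathrm{Ric}\geq0$, with constants depending only on $n$:

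- A nonnegative subharmonic function is bounded on $B_\rho$ by a constant times its average on $B_{2\rho}$ [LS].
- There is a cutoff $\chi\ge0$, equal to $1$ on $B_{2\rho}$ and supported in $B_{4\rho}$, with $|\Delta\chi|\le C\rho^{-2}$ [CC, Theorem 6.33].

Since $\Delta y_i$ is a nonnegative measure, $\int_{B_{2\rho}\cap M^\circ}\Delta y_i\le\int y_i\Delta\chi$. With (5) and volume doubling this gives
$$\sup_{B_\rho}y_j\le C\Big(1+\sum_{i<j}\sup_{B_{4\rho}}y_i\Big),\qquad1\le\rho\le4^{s-1}.$$
Starting from $y_0\le1$, induction bounds $y_j$ on $B(x,4^{s-j})$. In particular $w_s(x)\le C(n,s,J)$.

*Step 4: scaling.* Apply this bound to the metric $R^{-2}g$ and to the inner product for which the functions $f_a/(\sqrt N\sup_{B(x,4^sR)}|f_a|)$ are orthonormal. The tensor $W=W_s(f_1\wedge\dots\wedge f_N)$ has $J$ covariant indices, so
$$|W(x)|\le CR^{-J}\prod_a\sup_{B(x,4^sR)}|f_a|.$$
For $x\in M^\circ$ we have $W(x)\ne0$. Let $R\to\infty$. ∎

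## 3. A convex body

The number $r_j$ is at most the number of monomials of degree $j$. Hence $J(V)/N\to\infty$ as $N\to\infty$, and Proposition 1 shows that each $\mathcal O_t$ is finite-dimensional. There are only countably many distinct spaces $\mathcal O_t$, so we can choose a point $p$ lying in $M^\circ$ for all of them.

We use Okounkov's construction [LM]. Take coordinates $z$ centred at $p$. Let $z^{\nu(f)}$ be the lexicographically leading monomial in the lowest homogeneous part of $f$, and put $\Gamma_t=\nu(\mathcal O_t\setminus0)\subset\mathbb N^n$. Write $|x|=\sum x_i$ for $x\in\mathbb R^n_+$. Then
$$\#\Gamma_t=h(t),\qquad\sum_{\alpha\in\Gamma_t}|\alpha|=J(\mathcal O_t),\qquad\Gamma_t+\Gamma_{t'}\subset\Gamma_{t+t'}.$$
By (2), the lowest homogeneous parts of elements of $\mathcal O_t$ are closed under differentiation. So $\Gamma_t$ is *down-closed*: decreasing a positive coordinate of one of its points gives another of its points.

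Put $\lambda(\alpha)=\min\{t:\alpha\in\Gamma_t\}$. Choose $f_\alpha$ of degree $\lambda(\alpha)$ with $\nu(f_\alpha)=\alpha$ and leading coefficient $1$. Proposition 1 gives
$$\sum_{\alpha\in\Gamma_t}|\alpha|\le\sum_{\alpha\in\Gamma_t}\lambda(\alpha).\tag{6}$$

The union of the $\Gamma_t$ is a down-closed semigroup, hence a coordinate copy of $\mathbb N^m$ with $m\le n$. If $m=0$ then $h\equiv1$ and the theorems are trivial, so assume $m\ge1$.

**Lemma 2.** *There is a continuous, convex, $1$-homogeneous, coordinatewise nondecreasing function $u$ on $\mathbb R_+^m$, positive away from $0$, with*
$$u(\alpha)\le\lambda(\alpha)=u(\alpha)+o(|\alpha|).$$
*The body $K=\{u\le1\}$ satisfies $\Gamma_t\subset tK$, $h(t)/t^m\to\operatorname{vol}K$, and*
$$\int_K|x|\,dx\le\frac m{m+1}\operatorname{vol}K.\tag{7}$$

*Proof.* The function $\lambda$ is nondecreasing and subadditive, hence Lipschitz. By Fekete's lemma, $\lambda(\lfloor tx\rfloor)/t$ converges at rational $x$, and therefore locally uniformly. The limit $u$ is sublinear and nondecreasing, and $u\le\lambda$.

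So $\Gamma_t/t$ lies in $K$. For large $t$ it contains all points of $t^{-1}\mathbb N^m$ in any given compact subset of $\{u<1\}$. By (6), at least half of $\Gamma_t$ lies in $\{|\alpha|\le2t\}$, so $h(t)=O(t^m)$. Hence $K$ has finite volume, which forces $u>0$ away from $0$.

The limit of $h(t)/t^m$ follows. Dividing (6) by $t^{m+1}$ and letting $t\to\infty$ gives $\int_K|x|\le\int_Ku=\frac m{m+1}\operatorname{vol}K$. ∎

## 4. Proofs of Theorems C and B

### Proof of Theorem C

By Lemma 2 we may assume $m=n$, and we must show $n!\operatorname{vol}K\le v$. We combine the Gram determinant method (see [Li], [L2]) with Berman's local holomorphic Morse inequality [B]. Let $r$ be the distance from $p$.

*Functions of controlled growth.* Fix $\varepsilon\in(0,1)$ and a large integer $L$. For $k\ge L$ put $q=\lfloor k/L\rfloor$. Write each $\alpha\in kK\cap\mathbb N^n$ as $q\beta+\gamma$ with $0\le\gamma_i<q$, and set
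$$F_\alpha=f_\beta^q\prod_if_{e_i}^{\gamma_i}.$$
Here $|\beta|\le CL$, so $\lambda(\beta)\le u(\beta)+o(L)$. If $L$ is large enough, then
$$|F_\alpha|\le C^k(1+r)^{u(\alpha)+\varepsilon k},$$
with $C$ independent of $k$ and $\alpha$. The leading term of $F_\alpha$ is $z^\alpha$. The number of these functions is $N_k\sim k^n\operatorname{vol}K$.

*The Gram determinant.* For $0<t\le1$, let $G_k(t)$ be the Gram determinant of the $F_\alpha$ in $L^2(e^{-ktr^2}dV)$. Order the exponents as in the definition of $\nu$. Subtracting later functions from $F_\alpha$ leaves the coefficient of $z^\alpha$ equal to $1$. Cauchy's estimate near $p$ and Gram–Schmidt therefore give $G_k(1)\ge e^{-CkN_k}$.

For $0\le\mu\le2k$ we have $(1+r)^{2\mu}\le C^kt^{-\mu}e^{ktr^2/2}$. Bishop's theorem gives $\int e^{-tr^2/2}dV\le Ct^{-n}$. By Hadamard's inequality,
$$\log\frac{G_k(t)}{G_k(1)}\le\sum_\alpha\big(u(\alpha)+\varepsilon k+n\big)\log\frac1t+CkN_k.\tag{8}$$

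Let $B_{k,t}=\sum_a|E_a|^2e^{-ktr^2}$, where $E_a$ is an orthonormal basis of the span of the $F_\alpha$. Then $\int B_{k,t}=N_k$, and
$$-t\frac{d}{dt}\log G_k=k\int tr^2B_{k,t}\ge k\Big(N_k-\int(1-tr^2)_+B_{k,t}\Big).\tag{9}$$

*The density bound.* The value $B_{k,t}(x)$ is the supremum of $|F(x)|^2e^{-ktr(x)^2}$ over unit vectors $F$ in the span. Since $r^2$ is locally semiconcave, in a chart centred at $x$ we have
$$tr^2\le tr(x)^2+\operatorname{Re}\ell(z)+C\textstyle\sum|z_i|^2$$
with $\ell$ complex linear. Apply the submean inequality to $Fe^{-k\ell/2}$ on a polydisc of radius $k^{-1/2}$. This shows that $k^{-n}B_{k,t}$ is locally uniformly bounded.

Off the cut locus, choose holomorphic coordinates that are orthonormal at $x$ and in which
$$tr^2=\operatorname{Re}Q(z)+\textstyle\sum\mu_i|z_i|^2+o(\sum|z_i|^2),$$
with $Q$ holomorphic. Laplacian comparison gives $\sum\mu_i\le nt$. The submean inequality for $Fe^{-kQ/2}$ on the polydisc of radius $Ak^{-1/2}$ gives
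$$\limsup_kk^{-n}B_{k,t}(x)\le\Big(\int_{\max|z_i|<A}e^{-\sum\mu_i|z_i|^2}\Big)^{-1}.$$
As $A\to\infty$, the right side tends to $\pi^{-n}\prod(\mu_i)_+$, which is at most $(t/\pi)^n$.

*Conclusion.* Integrate (9) against $dt/t$ over $[t_0,1]$, divide by $k^{n+1}$, and apply Fatou's lemma and (8):
$$\int_{t_0}^1\Big(\operatorname{vol}K-\frac{t^n}{\pi^n}\int_M(1-tr^2)_+\Big)\frac{dt}t\le\Big(\frac n{n+1}+\varepsilon\Big)\operatorname{vol}K\,\log\frac1{t_0}+C.$$
Since $\operatorname{vol}B(p,R)=(v+o(1))\pi^nR^{2n}/n!$, the subtracted term tends to $v/(n+1)!$ as $t\to0$. Letting $t_0\to0$ and then $\varepsilon\to0$ gives $n!\operatorname{vol}K\le v$. ∎

By the equality case of the Bishop–Gromov theorem we obtain a rigidity criterion.

**(R)** *If $m=n$ and $n!\operatorname{vol}K\ge1$, then $M$ is holomorphically isometric to $\mathbb C^n$. This applies whenever $\Gamma_d\supset\{\alpha\in\mathbb N^n:|\alpha|\le d\}$ for some integer $d\ge1$.*

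### Proof of Theorem B

For an integer $k\ge1$, (6) gives
$$\sum_{\alpha\in\Gamma_d}(d+k-\lambda(\alpha))\le\sum_{\alpha\in\Gamma_d}(d+k-|\alpha|)\le\sum_{j<d+k}P_n(j)=\binom{n+d+k}{n+1}.$$
For $k=1$ the left side is at least $\sum_{j\le d}h(j)$. Equality forces $\Gamma_d$ to contain every $\alpha$ with $|\alpha|\le d$, and (R) applies.

For general $k$ the left side is at least $kh(d)$. With $c=d/(n+1)$,
$$\frac{h(d)}{P_n(d)}\le\frac{1+c}k\prod_{i=1}^{k-1}\Big(1+\frac{n+1}{d+i}\Big)\le\frac{(1+c)^k}{kc^{k-1}}.$$
For $k=1$ this is $1+c$. The last expression increases in $c$ for $c\ge k-1$, so for $k=\lceil c\rceil$ it is at most $(1+1/k)^k<e$. ∎

## 5. The exact bound in large degree

**Proposition 3.** *For each $m$ there is $d_1(m)$ with the following property. Let $K\subset\mathbb R_+^m$ be a down-closed convex body satisfying (7), and let $d\ge d_1(m)$ be an integer. If $dK$ contains a lattice point $\alpha$ with $|\alpha|>d$, then $\#(dK\cap\mathbb N^m)<P_m(d)$.*

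This gives Theorem A with $d_0(n)=\max_{m\le n}d_1(m)$. Indeed, $\Gamma_d\subset dK$ yields $h(d)\le P_m(d)\le P_n(d)$. Equality forces $m=n$ and $\Gamma_d=\{|\alpha|\le d\}$, so (R) applies.

*Proof.* For $m=1$, (7) says $K\subset[0,1]$, and we take $d_1(1)=1$.

Let $m\ge2$ and $P=P_m$. Suppose there are counterexamples $K=K_d$, with gauges $u=u_d$, along a sequence $d\to\infty$. Constants below are independent of $d$. Let $\theta$ be uniformly distributed on $S=\{x\in\mathbb R^m_+:|x|=1\}$.

*Step 1: $u\to1$ uniformly on $S$.* The maximum of a nonnegative affine function on a convex body is at most $m+1$ times its mean. So $K\subset\{|x|\le m\}$, and therefore
$$P(d)\le\#(dK\cap\mathbb N^m)\le d^m\operatorname{vol}K+O(d^{m-1}).$$
Any Hausdorff limit $K_\infty$ thus has volume at least $1/m!$. By (7),
$$\int_{K_\infty}(1-|x|)\ge\frac1{(m+1)!}=\int_{\mathbb R_+^m}(1-|x|)_+.$$
Hence $K_\infty$ is the standard simplex. It follows that $\max_K|x|\to1$ and, by down-closedness, that $u(e_i)\to1$. Convexity gives the claim. We may assume $\frac12\le u\le2$ on $S$.

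Put $\rho=d/u(\theta)$ and $s^2=\mathbb E(\rho-d)^2$. In polar coordinates, (7) reads $\mathbb E[\rho^m(\rho-d)]\le0$. Since $\rho/d\to1$ uniformly, this gives
$$\mathbb E(\rho-d)\le-(m+o(1))\,s^2/d.\tag{10}$$
By Taylor's formula, for some $c>0$ and all large $d$,
$$\mathbb EP(\rho)-P(d)\le\frac{d^{m-2}s^2}{(m-1)!}\Big(-m+\frac{m-1}2+o(1)\Big)\le-c\,d^{m-2}s^2.\tag{11}$$

*Step 2: counting by a random walk.* Given $\theta$, let $X_j$ be the sum of $j$ independent steps, each equal to $e_i$ with probability $\theta_i$. This is Pólya's urn. By Dirichlet's integral, $X_j$ is unconditionally uniform on $\{\alpha\in\mathbb N^m:|\alpha|=j\}$.

Let $\tau=\max\{j:X_j\in dK\}$. Since $K$ is down-closed,
$$\#(dK\cap\mathbb N^m)=\sum_j\binom{m-1+j}{m-1}\mathbb P(\tau\ge j)=\mathbb EP(\tau).\tag{12}$$
By Step 1, $\tau\le2d$ and $\tau/d\to1$ uniformly.

*Step 3: $s$ is bounded.* For almost every $\theta$ the gradient $w=\nabla u(\theta)$ exists. It satisfies $0\le w_i\le2$, $w\cdot x\le u(x)$ and $w\cdot\theta=u(\theta)=:U$. Given $\theta$, the walk $w\cdot X_j$ has steps of mean $U$ and variance $\sigma^2=\sum\theta_i(w_i-U)^2$. Let $T$ be the first time it exceeds $d$. Then $\tau\le T-1$.

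Lorden's inequality [Lo] says that the expected overshoot is at most the second moment of a step divided by its mean. With Wald's identity this gives
$$\mathbb E[T-1-\rho\mid\theta]\le\sigma^2/U^2.$$
Wald's second identity gives $\mathbb E[(w\cdot X_T-UT)^2\mid\theta]=\sigma^2\,\mathbb E[T\mid\theta]$. Since the overshoot is at most $2$,
$$\mathbb E[(T-1-\rho)^2\mid\theta]\le C(1+d\sigma^2).$$
Expanding $P(\min\{T-1,2d\})$ about $\rho\le2d$, we get
$$\mathbb E[P(\tau)\mid\theta]\le P(\rho)+Cd^{m-2}(1+d\sigma^2).\tag{13}$$

To bound $\sigma^2$, put $\theta^{(i)}=\theta+\frac{\theta_i}2(\theta-e_i)\in S$. The map $\theta\mapsto\theta^{(i)}$ is injective, with Jacobian $(\frac12+\theta_i)(1+\frac{\theta_i}2)^{m-2}\ge\frac12$. Convexity gives
$$\theta_i(U-w_i)\le2\big(u(\theta^{(i)})-u(\theta)\big).$$
Also $\sigma^2\le2\sum\theta_i|w_i-U|=4\sum\theta_i(U-w_i)_+$. Therefore
$$\mathbb E\sigma^2\le C\,\mathbb E|u(\theta)-1|\le Cs/d.$$
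Combining this with (11)–(13) gives $0\le-cs^2+Cs+C$. So $s$ is bounded.

*Step 4: rounding.* The concave functions $g_d=d(1-u)=u\cdot(\rho-d)$ are bounded in $L^2(S)$. A subsequence converges, in $L^1$ and locally uniformly in the interior, to a concave function $g$. By (10), $\mathbb Eg\le0$.

Fix an interior point $y_0$ of $S$. For all $y\in S$,
$$g_d(y)\le2g_d\big(\tfrac{y+y_0}2\big)-g_d(y_0).$$
So $\sup g_d$ is bounded above, and if $g\equiv0$ then $\limsup_d\sup g_d\le0$. But the assumed lattice point gives $g_d(\alpha/|\alpha|)\ge d/(d+1)$. Hence $g\not\equiv0$.

It follows that $\mathbb E\lfloor g\rfloor<0$. Otherwise $g$ would be integer-valued almost everywhere with mean zero, and so identically zero by continuity.

The inequality $u(X_\tau)\le d$ says $\tau-d\le(\tau/d)\,g_d(X_\tau/\tau)$. So $\tau-d$ is uniformly bounded above. The walk does not depend on $d$, and $X_j/j\to\theta$ almost surely. Since $\tau-d$ is an integer,
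$$\limsup_d(\tau-d)\le\lfloor g(\theta)\rfloor\quad\text{almost surely}.$$
By Fatou's lemma,
$$\limsup_d\frac{\mathbb EP(\tau)-P(d)}{d^{m-1}}\le\frac{\mathbb E\lfloor g\rfloor}{(m-1)!}<0.$$
By (12), this contradicts the choice of $K_d$. ∎

## 6. Surfaces and low degrees

Let $D=dK$, and let $c_i$ be $m+1$ times the mean of $x_i$ on $D$. Then
$$\max_Dx_i\le c_i,\qquad\sum_ic_i\le md,\qquad m!\operatorname{vol}D\le\prod_ic_i.\tag{14}$$
The first inequality was recalled in Step 1 of §5, and the second is (7). The third follows from
$$\frac{\operatorname{vol}D}{m+1}=\int_D\Big(1-\sum\frac{x_i}{c_i}\Big)\le\int_{\mathbb R^m_+}\Big(1-\sum\frac{x_i}{c_i}\Big)_+=\frac{\prod c_i}{(m+1)!}.$$

### 6.1. The case $m=2$

If $\Gamma_d$ lies on an axis, then (6) and $\lambda(0)=0$ give $h(d)\le2d<P_2(d)$.

Otherwise $Q=\operatorname{conv}\Gamma_d\subset D$ is a down-closed lattice polygon. Let $\ell_1,\ell_2$ be the lengths of its sides on the axes. Let $a_1,a_2\ge0$ be the lengths of its upper horizontal and right vertical sides. Every other primitive boundary segment has $\ell^1$-length at least $2$. So the number $b$ of boundary lattice points satisfies
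$$b\le\tfrac32(\ell_1+\ell_2)+\tfrac12(a_1+a_2).$$

The horizontal width of $D$ is concave in the height. On $[0,\ell_2]$, replace it by the affine function with the same integral $A$ and the same value at $\ell_2$, and discard the part above $\ell_2$. Neither operation increases the mean height. Since $2A\le c_1c_2$, we get
$$c_2-\ell_2\ge\frac{a_1\ell_2^2}{2A}\ge\frac{a_1\ell_2^2}{c_1c_2}.$$
If $\ell_2\ge2c_2/3$, this gives $c_2-\ell_2\ge a_1c_2/(3c_1)$. If $\ell_2<2c_2/3$, the same bound follows from $a_1\le c_1$. The symmetric bound holds too.

Say $c_1\ge c_2$, and put $\delta=(c_1-c_2)/2$. By (14),
$$b\le3d+\frac{a_1}{c_1}\delta\le3d+\delta,\qquad 2\operatorname{area}Q\le2\operatorname{area}D\le d^2-\delta^2.$$
The integer $j=d^2-2\operatorname{area}Q$ is at least $\delta^2$, hence at least $\delta$. Pick's theorem gives
$$2(h(d)-1)\le d^2+3d-j+\delta\le d^2+3d.$$
That is, $h(d)\le P_2(d)$.

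Equality requires $j=\delta\in\{0,1\}$. If $j=\delta=1$, it also requires $Q=D$ and $a_1=c_1$. Then $D$ is a rectangle, so $c_1=3a_1/2$, a contradiction. If $j=0$ and $n=2$, then (R) applies. Thus $d_0(2)=1$ works.

### 6.2. Degrees one and two

For $d=1$, (6) and $\lambda(0)=0$ force $\Gamma_1\subset\{0,e_1,\dots,e_m\}$.

For $d=2$, make a generic linear change of the coordinates in §3. By Galligo's theorem [E, §15.9], the leading monomials of a space of forms in generic coordinates are closed under replacing a factor $z_j$ by $z_i$ with $i<j$. Hence
$$\alpha+e_j\in\Gamma_2,\ i<j\quad\Longrightarrow\quad\alpha+e_i\in\Gamma_2.\tag{15}$$

Suppose $h(2)>P_m(2)$, so that $m\ge3$. Let $A$ be the set of $\alpha\in\mathbb N^m\setminus\Gamma_2$ with $|\alpha|\le2$, and let $B$ be the set of $\alpha\in\Gamma_2$ with $|\alpha|\ge3$. Then $\#A<\#B$. By (6), $\sum_{\Gamma_2\setminus0}(|\alpha|-2)\le0$, so $\#B\le m$ and $\#A\le m-1$.

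By down-closedness every $e_i$ lies in $\Gamma_2$, and by (15) so does $3e_1$. Thus $c_1\ge3$, and (14) gives
$$m!\operatorname{vol}D\le3\Big(2-\frac1{m-1}\Big)^{m-1}<\tfrac32e^{-1/2}\,2^m<0.91\cdot2^m.\tag{16}$$

We now find too many simplices in $D$. Put $e_0=0$, and identify the integer interval $[i,j]$ with $e_i+e_j$. A *chain* shrinks an interval to a point by deleting one endpoint at a time.

The $2^m$ chains from $[0,m]$ span lattice $m$-simplices in $\{|x|\le2\}$ with disjoint interiors. To see this, put $x_0=2-|x|$. Each interval of a chain involves an index absent from the later ones, so the vertices are affinely independent. For an interior point, the sign of $x_0-x_m$ determines the first deletion, and the first vertex has coefficient $\min(x_0,x_m)$. Subtracting and repeating recovers the chain. Likewise, the $2^{m-1}$ chains from $[1,m]$, joined to $3e_1$, give simplices with disjoint interiors in $\{|x|\ge2\}$. The simplex of any chain avoiding $A$ lies in $D$.

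By (15), $A$ is closed under increasing endpoints. Sort its intervals into rows by their right endpoints $m,m-1,\dots$. The nonempty rows have strictly decreasing lengths.

*Claim.* For any such family $A$, consider the chains from the interval with $N$ elements ending at $m$, and put $k=N-\#A$. The proportion $q$ of chains meeting $A$ is at most $\frac45(\frac58)^k$, unless $A$ has exactly one row and $k\le0$.

The claim is trivial if $A$ is empty or $k<0$. With one row and $k\ge1$, we have $q=2^{-k}$. With row lengths $(2,1)$, we have $q=(k+3)2^{-k-2}$. Both satisfy the bound. In the remaining cases there are at least two rows, and the first has length at least $3$. Deleting the left endpoint lowers $k$ by $1$. Deleting the right endpoint removes the first row and raises $k$ by at least $2$. The claim follows by induction on $N$, since $1+(\frac58)^3\le2\cdot\frac58$.

We have $k\ge2$ for $[0,m]$ and $k\ge1$ for $[1,m]$. Therefore
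$$m!\operatorname{vol}D\ge\tfrac{11}{16}\,2^m+\tfrac12\,2^{m-1}=\tfrac{15}{16}\,2^m,$$
contradicting (16). This completes the proof of Theorem A. ∎

## 7. Proof of Corollary D

Let $Y$ be the Sasakian manifold. Its cone is Kähler with $\mathrm{Ric}\ge0$. Write $I$ for the complex structure and $\xi=Ir\partial_r$. Eigenvalues in $[0,4n]$ correspond to real homogeneous harmonic functions on the cone of degree in $[0,2]$.

We use [HS, Theorem 2.14], which holds on Kähler cones with $\mathrm{Ric}\geq0$. Such a function of degree less than $2$ is pluriharmonic. One of degree $2$ is the sum of a homogeneous pluriharmonic function and a $\xi$-invariant one $\phi$. For the latter, $\nabla\phi$ is holomorphic and $\mathrm{Ric}(\nabla\phi)=0$.

*Pluriharmonic functions.* A homogeneous pluriharmonic function $\psi$ of degree $\mu>0$ is the real part of the holomorphic function $\psi-i\xi\psi/\mu$. Let $\mathcal O_t$ now be the span of the homogeneous holomorphic functions of degree in $[0,t]$.

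Proposition 1 holds for homogeneous bases. Indeed, $|W|$ is homogeneous of degree $\kappa=\sum\deg f_a-J$, and (1) at a maximum of $|W|$ on $Y$ gives $\kappa\ge0$. Section 3 and the inequalities of §6 use nothing more, so $h(2)\le P_n(2)$. The pluriharmonic functions therefore contribute at most $2P_n(2)-1=n^2+3n+1$ real dimensions.

*Invariant functions.* Here we follow [CWZ]. The field $I\nabla\phi$ is holomorphic and Hamiltonian, hence Killing. It is tangent to $Y$ and commutes with $\xi$.

A Killing field of $Y$ commuting with $\xi$ is determined by its $1$-jet at a point. If it vanishes there, its derivative lies in $\mathfrak u(n-1)$. So these fields form a space of dimension at most $(2n-1)+(n-1)^2=n^2$. This space contains $\xi=I\nabla(r^2/2)$, and $r^2$ is not harmonic. The functions $\phi$ therefore contribute at most $n^2-1$ dimensions.

The total is at most $2n^2+3n$, which is the value for the round sphere.

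*Equality.* In this case the fields $\xi$ and $I\nabla\phi$ span every tangent space of $Y$, so the cone is Ricci-flat. Every isotropy algebra is the full $\mathfrak u(n-1)$. The curvature tensor of the cone vanishes in the directions $\partial_r$ and $\xi$. On their orthogonal complement it is $U(n-1)$-invariant, so it has constant holomorphic sectional curvature there. Being Ricci-flat, it vanishes. Hence $Y=S^{2n-1}/G$ for a finite group $G$. Equality forces all linear functions to be $G$-invariant, so $G$ is trivial. ∎

## References

- [B] R. Berman, *Bergman kernels and local holomorphic Morse inequalities*, Math. Z. 248 (2004).
- [CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).
- [CFYZ] B.-L. Chen, X.-Y. Fu, L. Yin, X.-P. Zhu, *Sharp dimension estimates of holomorphic functions and rigidity*, Trans. Amer. Math. Soc. 358 (2006).
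- [CWZ] J. Chu, F. Wang, K. Zhang, *The rigidity of eigenvalues on Kähler manifolds with positive Ricci lower bound*, J. Reine Angew. Math. 820 (2025).
- [E] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.
- [HS] H.-J. Hein, S. Sun, *Calabi–Yau manifolds with isolated conical singularities*, Publ. Math. IHÉS 126 (2017).
- [L1] G. Liu, *Three-circle theorem and dimension estimate for holomorphic functions on Kähler manifolds*, Duke Math. J. 165 (2016).
- [L2] G. Liu, *Dimension estimate of polynomial growth holomorphic functions*, Peking Math. J. 4 (2021).
- [Li] P. Li, *Harmonic sections of polynomial growth*, Math. Res. Lett. 4 (1997).
- [LM] R. Lazarsfeld, M. Mustață, *Convex bodies associated to linear series*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
- [Lo] G. Lorden, *On excess over the boundary*, Ann. Math. Statist. 41 (1970).
- [LS] P. Li, R. Schoen, *$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds*, Acta Math. 153 (1984).
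- [LT] P. Li, L.-F. Tam, *Linear growth harmonic functions on a complete manifold*, J. Differential Geom. 29 (1989).
- [LZ] K. Lyu, K. Zhang, *Quantized volume comparison for Fano manifolds, II*, arXiv:2608.17397.
- [Ni] L. Ni, *A monotonicity formula on complete Kähler manifolds with nonnegative bisectional curvature*, J. Amer. Math. Soc. 17 (2004).
- [O] OpenAI, *A three-dimensional counterexample to integer-degree harmonic dimension comparison*, preprint, September 2026.
- [W] H. Wang, *A dimension estimate for polynomial growth holomorphic functions*, arXiv:2610.16174.
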